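\documentclass[11pt, a4paper]{amsart}

\usepackage{mathtools}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\BdR}{\mathrm{B}_{\mathrm{dR}}}
\newcommand{\Bst}{\mathrm{B}_{\mathrm{st}}}

\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
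\DeclareMathOperator{\Sh}{Sh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{setup}{Setup}

\title{Nowhere density of special loci in the $p$-adic topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Maulik and Poonen that the Mumford--Tate group in a family of abelian varieties drops only on a $p$-adically nowhere dense set. The same holds for Galois images of abelian varieties, for motivic Galois groups in smooth projective families, and for Hodge loci in arbitrary Shimura varieties.
\end{abstract}

\maketitle
\tableofcontents

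\section{Introduction}

In a family of complex abelian varieties, the Mumford--Tate group is constant outside a countable union of proper subvarieties of the base. This union can be dense in the Euclidean topology, as the CM points of a modular curve show, and over a countable field it is not obvious that it misses any point. Serre in \cite{serre} and Noot in \cite{noot} proved that it does, using Hilbert irreducibility, and Andr\'e in \cite{andre} extended this to the motivic Galois group of any smooth projective family.

Maulik and Poonen discovered that such loci can be much smaller in the $p$-adic topology. For a family with good reduction, the loci where the Picard number or the endomorphism ring jumps are nowhere dense \cite[Theorem 1.7, Proposition 1.13]{mp}. They conjectured that the same is true where the dimension of the Mumford--Tate group drops \cite[Remark 1.14]{mp}. Their method rests on a $p$-adic Lefschetz $(1,1)$ theorem, and they could treat classes of higher degree only by assuming a $p$-adic variational Hodge conjecture. Recently, Fu has studied the related conjecture that the Hecke orbit of a proper subvariety of a Shimura variety is nowhere dense, with partial results for varieties of Hodge type in \cite{fu1} and results for Drinfeld-uniformized varieties in \cite{fu2}.

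We prove the conjecture of Maulik and Poonen, without any hypothesis on the reduction. Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$, and let $C$ be the completion of $\Kbar$. The main example is $C=\CC_p$. We write $G(X)$ for Andr\'e's motivic Galois group of a smooth projective variety $X$.

\begin{theorem}\label{mainthm}
Let $B$ be an irreducible variety over $C$ with geometric generic point $\bar\eta$.
\begin{enumerate}
\item For every abelian scheme $\calA\to B$, the set
\[\{b\in B(C) \mid \dim \MT(\calA_b)<\dim\MT(\calA_{\bar\eta})\}\]
is nowhere dense in $B(C)$.
\item For every smooth projective morphism $\calX\to B$ with connected fibers, the set
\[\{b\in B(C) \mid \dim G(\calX_b)<\dim G(\calX_{\bar\eta})\}\]
is nowhere dense in $B(C)$.
\end{enumerate}
\end{theorem}

The method also applies to Shimura varieties that are not known to carry a family of motives. The \emph{Hodge locus} of an irreducible subvariety $B$ of a Shimura variety is the union of the intersections $B\cap Z$, where $Z$ runs over the special subvarieties that do not contain $B$.

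\begin{theorem}\label{shimurathm}
Fix a field isomorphism $\CC\cong\Qbar_p$. Let $B$ be an irreducible subvariety of a complex Shimura variety of any type. Then the $\CC_p$-points of the Hodge locus are nowhere dense in $B(\CC_p)$.
\end{theorem}

Taking for $B$ a connected component, we see that the union of all special subvarieties of positive codimension is nowhere dense. This settles the conjecture on Hecke orbits for every subvariety that is not Hodge generic. Over number fields we obtain the following refinement of the theorem of Serre and Noot. It does not assume the Mumford--Tate conjecture.

\begin{theorem}\label{galoisthm}
Let $\calA\to B$ be an abelian scheme over a smooth geometrically connected variety over a number field $F\subset\CC_p$. There is a dense open subset $\Omega\subseteq B(\CC_p)$ such that for every $b\in\Omega\cap B(\Qbar)$, the image of $\Gal(\Qbar/F(b))$ in $\GL(T_p\calA_b)$ is open in the image of $\pi_1(B,b)$.
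\end{theorem}

For a general smooth projective family, we do not prove that the whole Hodge locus is nowhere dense, since Hodge classes are not known to be motivated. Corollary \ref{hodgecor} gives an unconditional statement in this direction. For other results on these loci, see \cite{bbu} on algebraic Hodge generic points, \cite{cadoret,cs} on the degeneration of Galois images, and \cite{hk} on their local analogues.

The proofs go as follows.

Instead of deforming cycles, we only ask whether a de Rham class stays in the Hodge filtration under parallel transport. We call such a class persistent. This is an algebraic condition, so it can be verified over $C$ and used over $\CC$. In Section \ref{reduction-section} we show that a point is generic as soon as its special tensors of a fixed bounded degree persist.

Section \ref{key-section} contains the $p$-adic argument. A theorem of Shimizu \cite{shimizu} places the special classes of all fibers over a small polydisc in a single finite-dimensional $\QQ_p$-vector space. As in \cite{mp}, their loci are then cut out by a finite-dimensional space of power series. These series have only finitely many reductions, so one condition on the residue of a point avoids all the loci at once. The outcome is Proposition \ref{keyprop}.

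In Section \ref{proof-section} we deduce the three theorems. Section \ref{note-section} adds a sharper statement for families over curves.

\section{Preliminaries}

\begin{notation}
The fields $K$ and $C$ are as in the introduction, and $k$ is the residue field of $C$. For a variety $B$ over $C$, the set $B(C)$ carries the analytic topology. For a vector space or local system $V$ we put $T^j(V)\coloneqq V^{\otimes j}\otimes (V^{\vee})^{\otimes j}$. Reductive groups need not be connected.
\end{notation}

\subsection{Motivated classes}

We recall what we need from \cite{andre}. Let $X$ be a smooth projective connected variety of dimension $n$ over an algebraically closed field of characteristic $0$. We use Betti, \'etale or de Rham cohomology.

\begin{definition}\label{motdef}
A class in $H^{2r}(X)(r)$ is \emph{motivated} if it has the form $\mathrm{pr}_{X*}(\beta\cup *\gamma)$. Here $Y$ is a smooth projective variety, $\beta$ and $\gamma$ are classes of algebraic cycles on $X\times Y$ with rational coefficients, and $*$ is the Lefschetz involution of a product polarization.
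\end{definition}

Over $\CC$, put $V=H^*(X,\QQ)$, so that $V^{\otimes a}\otimes(V^\vee)^{\otimes c}\cong H^*(X^{a+c},\QQ(cn))$. The motivic Galois group $G(X)\subseteq\GL(V)$ is the subgroup fixing the motivated classes in all these spaces.

\begin{theorem}\cite[0.4, 0.5, 0.6.2, \S 2, \S 4.6]{andre}\label{andrethm}
\begin{enumerate}
\item The $\QQ$-vector space of motivated classes does not depend on the cohomology theory, and is unchanged by extensions of algebraically closed fields.
\item The group $G(X)$ is reductive, and its invariant tensors are exactly the motivated ones.
\item In a smooth projective family over a connected complex variety, a global section of $R^{2r}f_*\QQ(r)$ that is motivated at one point is motivated at every point.
\item Hodge classes on abelian varieties are motivated. Hence $G(A)\cong\MT(A)$ for an abelian variety $A$.
\end{enumerate}
\end{theorem}

Over an arbitrary algebraically closed field of characteristic $0$, we define $\dim G(X)$ and $\dim\MT(A)$ by embedding a countable algebraically closed field of definition into $\CC$. By (1) and (4), the choices do not matter.

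\subsection{De Rham local systems}

A \emph{polydisc} in a smooth variety $B$ over $C$ is an affinoid open isomorphic to $\Sp C\langle z_1,\dots,z_d\rangle$. Polydiscs form a basis of the topology of $B(C)$, and a vector bundle with integrable connection has a basis of horizontal sections on every small enough polydisc around a given point. If $B$ is defined over $\Kbar$, then $B(\Kbar)$ is dense in $B(C)$, and these polydiscs can be taken to be defined over finite extensions of $K$. A proper closed subvariety of an irreducible variety over $C$ is nowhere dense.

Let $S$ be a smooth variety over $K$ and $\VV$ a $\QQ_p$-local system on $S$ that is de Rham in the sense of \cite{scholze}. It has an associated vector bundle $\calV$ on $S^{\mathrm{an}}$, with an integrable connection and a filtration $\Fil^\bullet$ by subbundles. The construction commutes with tensor operations and pullback \cite{scholze,lz}. In particular the fiber at $s\in S(\Kbar)$ is
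\[\calV_s=\bigcup_{L}(\VV_s\otimes_{\QQ_p}\BdR)^{\Gal(\Kbar/L)},\]
where $L$ runs over the finite extensions of $K(s)$.

\begin{definition}\label{tatedef}
\leavevmode
\begin{enumerate}
\item For $s\in S(\Kbar)$, an \emph{\'etale class} in $\calV_s$ is an element $v\otimes 1$, where $v\in\VV_s$ is fixed by an open subgroup of the Galois group.
\item For $s\in S(C)$, an element $\alpha\in\calV_s$ is a \emph{Tate class} if it spreads out to a family of \'etale classes. That is, there are a smooth variety $Z$ over $\Kbar$, a morphism $\phi\colon Z\to S_{\Kbar}$, a point $\zeta\in Z(C)$ over $s$, and a horizontal section $\tilde\alpha$ of $\phi^*\calV$ on $Z_C^{\mathrm{an}}$ such that $\tilde\alpha(\zeta)=\alpha$ and $\tilde\alpha(\zeta')$ is an \'etale class for all $\zeta'\in Z(\Kbar)$.
\end{enumerate}
\end{definition}

\'Etale classes are Tate classes, and they lie in $\Fil^0$. Since $Z(\Kbar)$ is dense in $Z(C)$, every Tate class lies in $\Fil^0$.

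\begin{theorem}\cite[Theorem 8.8]{scholze}, \cite[\S 3]{bs}\label{comparison}
Let $f\colon\calX\to S$ be smooth and projective. Then $R^if_*\QQ_p$ is de Rham, and its associated bundle is the relative de Rham cohomology with the Gauss--Manin connection and the Hodge filtration. This identification commutes with base change. On fibers it respects cup products, Poincar\'e duality and cycle classes.
\end{theorem}

\begin{lemma}\label{motivatedtate}
In the situation of Theorem \ref{comparison}, let $\VV=R^{2r}f_*\QQ_p(r)$. For every $s\in S(C)$, the motivated classes in $\calV_s=H^{2r}_{\mathrm{dR}}(\calX_s)(r)$ are Tate classes.
\end{lemma}

\begin{proof}
Suppose first that $s\in S(\Kbar)$. The data of Definition \ref{motdef} can be chosen over a finite extension of $K$, so the \'etale realization of a motivated class is fixed by an open subgroup. The Lefschetz involution is built from powers of the Lefschetz operator and their inverses. Hence Theorem \ref{comparison} matches the two realizations, and the de Rham realization is an \'etale class.

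In general, the point $s$ and the data of Definition \ref{motdef} are defined over a smooth finitely generated $\Kbar$-subalgebra $R\subset C$. After localizing $R$, the auxiliary variety is smooth and the cycles are flat over $Z=\Spec(R)$. The formula $\mathrm{pr}_*(\beta\cup*\gamma)$ in relative de Rham cohomology gives a horizontal section $\tilde\alpha$ whose values are all motivated. By the first case it satisfies Definition \ref{tatedef}.
\end{proof}

\section{Persistent classes and monodromy}\label{reduction-section}

Here we give a criterion for a point to be generic that involves only finitely many tensor spaces.

\begin{definition}
Let $\calV$ be a filtered vector bundle with integrable connection on a smooth algebraic or analytic variety $B$ in characteristic $0$, and let $b$ be a rational point. An element $\alpha\in\calV_b$ extends uniquely to a horizontal section over $\widehat{\calO}_{B,b}$. We say that $\alpha$ \emph{persists} if this section lies in $\Fil^0$.
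\end{definition}

The persistent vectors form a linear subspace of $\Fil^0\calV_b$. Persistence is unaffected by analytification and by extension of the ground field.

Now let $B$ be a smooth connected complex variety, and let $V$ be the rational fiber at $b$ of a direct sum of polarizable integral variations of Hodge structure on $B$. We denote by $M_b\subseteq\GL(V)$ the identity component of the Zariski closure of the monodromy group. It is semisimple, and at a Hodge generic point it is a normal subgroup of the Mumford--Tate group (\cite[\S 4.2]{deligne}, \cite[\S 5]{andre92}).

\begin{proposition}\label{criterion}
There is an integer $m$, depending only on $\dim V$, with the following property. Let $H\subseteq\GL(V)$ be a reductive group over $\QQ$. If the $H$-invariants in $T^1(V),\dots,T^m(V)$ have weight $0$ and persist, then $M_b\subseteq H$.
\end{proposition}

The proposition is the combination of the next two lemmas. The first is a standard argument.

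\begin{lemma}\label{persistlemma}
In a polarizable integral variation of Hodge structure of weight $0$ on $B$, the space of persistent vectors at $b$ is stable under monodromy. A rational persistent vector has finite monodromy orbit.
\end{lemma}

\begin{proof}
Let $\alpha$ persist, and extend it to a horizontal section on the universal cover of $B$. Its image in $\calV/\Fil^0$ is holomorphic and vanishes to infinite order at a point, so it vanishes identically. Hence all monodromy translates of $\alpha$ persist.

If $\alpha$ is rational, these translates are Hodge classes at $b$. They lie in a common lattice and have the same square under the polarization, which is definite on Hodge classes. So there are finitely many of them.
\end{proof}

The second lemma is a variant of Larsen's alternative, for which see \cite{katz}. We need it for disconnected $H$, because motivic Galois groups are not known to be connected.

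\begin{lemma}\label{grouplemma}
For every $N$ there is an integer $m$ with the following property. Let $V$ be a vector space of dimension $N$ in characteristic $0$, let $H\subseteq\GL(V)$ be reductive, and let $M\subseteq\GL(V)$ be connected and semisimple. If $M$ fixes the $H$-invariants in $T^j(V)$ for all $j\leq m$, then $M\subseteq H$.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed. By Jordan's theorem there is an integer $J$ such that every finite subgroup of $\GL_{N^2}$ has an abelian subgroup of index at most $J$. Take $m=2J$.

Let $i\leq J$. An $H$-stable subspace of $\End(V)^{\otimes i}$ is the image of an $H$-equivariant projector. This projector is an $H$-invariant element of $T^{2i}(V)$, so the subspace is also $M$-stable. Applying this to $\Lie H\subseteq\End(V)$ shows that $M$ normalizes $H^\circ$.

Let $\mathfrak z\subseteq\End(V)$ be the algebra of endomorphisms commuting with $H^\circ$. We claim that $M$ centralizes $\mathfrak z$. The group $H$ acts on $\mathfrak z$ through a finite group, and $\mathfrak z$ is spanned by common eigenvectors of an abelian subgroup of index at most $J$. Let $x_1$ be such an eigenvector, and let $x_1,\dots,x_i$ span the distinct lines in its $H$-orbit, so that $i\leq J$. The product $x_1\cdots x_i\in\Sym^i\End(V)$ spans an $H$-stable line, which is therefore $M$-stable. By unique factorization, $M$ permutes the lines spanned by $x_1,\dots,x_i$. As $M$ is connected and has no nontrivial characters, it fixes $x_1$. This proves the claim.

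A connected group normalizing the connected reductive group $H^\circ$ acts on it by inner automorphisms. So every element of $M$ has the form $hz$ with $h\in H^\circ$ and $z\in\mathfrak z^\times$. By the claim, $z$ is central in $\mathfrak z$. Commutators of such elements lie in $H^\circ$, hence $M=[M,M]\subseteq H^\circ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Take $m$ as in Lemma \ref{grouplemma}. By Lemma \ref{persistlemma}, the $H$-invariants in $T^j(V)$ for $j\leq m$ have finite monodromy orbits, so $M_b$ fixes them.
\end{proof}

\section{Tate classes on a polydisc}\label{key-section}

All three theorems rest on the following statement.

\begin{proposition}\label{keyprop}
Let $\VV$ be a de Rham local system on a smooth variety $S$ over $K$. Let $B$ be a smooth variety over $C$ and $\psi\colon B\to S_C$ a morphism. Then there is a dense open subset $\Omega\subseteq B(C)$ such that for every $b\in\Omega$, all Tate classes in $\calV_{\psi(b)}$ persist in $\psi^*\calV$.
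\end{proposition}

We first recall the relative $p$-adic monodromy theorem.

\begin{setup}
Let $A=K\langle z_1^{\pm1},\dots,z_d^{\pm1}\rangle$, and let $\mathcal G_A$ be its absolute Galois group in the sense of \cite{shimizu}. The horizontal period rings $\Bst^\nabla\subseteq\BdR^\nabla$ are obtained by applying Fontaine's constructions to the completed integral closure of $A^\circ$ on which $\mathcal G_A$ acts. They are functorial in this perfectoid ring, and $\Bst^\nabla$ carries a Frobenius $\varphi$. We fix one branch of the logarithm throughout. For a finite extension $L$ of $K$, we write $L_0$ for the fraction field of the Witt vectors of its residue field, and $K_0^{\mathrm{ur}}$ for the union of the fields $L_0$.
\end{setup}

\begin{theorem}\cite[Theorem 1.9 and the preceding discussion]{shimizu}\label{shimizuthm}
Let $\VV$ be a de Rham local system on $\Sp A$ that admits a $\ZZ_p$-lattice, and let $V$ be the corresponding representation of $\mathcal G_A$. Assume that $\calV$ has a basis of horizontal sections. Then, after a finite extension of $K$, the representation $V$ is horizontal semistable. Thus
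\[D\coloneqq(V\otimes_{\QQ_p}\Bst^\nabla)^{\mathcal G_A}\]
has dimension $\dim V$ over $K_0$, and $D\otimes_{K_0}K=(V\otimes_{\QQ_p}\BdR^\nabla)^{\mathcal G_A}$ is the space of horizontal sections of $\calV$.
\end{theorem}

It follows that parallel transport respects Frobenius, a consequence that is also worked out in \cite[\S 3]{bs}. We use it in the following form.

\begin{lemma}\label{finitedim}
Let $\VV$ be a de Rham local system on a smooth variety $S$ over $K$. Every point of $S(C)$ has an affinoid neighborhood $U$ with a finite-dimensional $\QQ_p$-vector space $\Lambda$ of horizontal sections of $\calV$ on $U$, such that every Tate class at a point $s\in U(C)$ equals $\lambda(s)$ for some $\lambda\in\Lambda$. Both $U$ and the sections in $\Lambda$ are defined over a finite extension of $K$.
\end{lemma}

\begin{proof}
After enlarging $K$, the given point lies in a polydisc defined over $K$ on which $\calV$ has a basis of horizontal sections. Replacing some coordinates $z_i$ by $z_i+1$, we may assume that it lies in $U=\{|z_1|=\dots=|z_d|=1\}=\Sp A$. The local system admits a lattice because it comes from the smooth algebraic variety $S$. Enlarge $K$ as in Theorem \ref{shimizuthm} and put
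\[\Lambda\coloneqq(D\otimes_{K_0}K_0^{\mathrm{ur}})^{\varphi=1}\subseteq D\otimes_{K_0}\Kbar.\]
This is a space of horizontal sections. The fixed field of $\varphi$ on $K_0^{\mathrm{ur}}$ is $\QQ_p$, so $\QQ_p$-independent elements of $\Lambda$ are independent over $K_0^{\mathrm{ur}}$. Hence $\dim_{\QQ_p}\Lambda\leq\dim V$, and $\Lambda$ is defined over a finite extension of $K$.

Let $s\in U(\Kbar)$ and let $v\otimes1$ be an \'etale class at $s$. Choose a finite extension $L$ of $K$ such that $s\in U(L)$ and $\Gal(\Kbar/L)$ fixes $v$. Extending $s$ to the integral closure of $A^\circ$ gives compatible maps $\Bst^\nabla\to\Bst$ and $\BdR^\nabla\to\BdR$. They are equivariant for the decomposition group, which surjects onto $\Gal(\Kbar/L)$. We obtain a $\varphi$-equivariant map
\begin{equation}\label{specialization}
D\otimes_{K_0}L_0\longrightarrow(\VV_s\otimes\Bst)^{\Gal(\Kbar/L)},
\end{equation}
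whose composite with the inclusion into $\calV_s$ is evaluation of horizontal sections at $s$. Evaluation is injective, and the target of \eqref{specialization} has dimension at most $\dim V$ over $L_0$. So \eqref{specialization} is bijective. Since $v\otimes 1$ lies in the target and is fixed by $\varphi$, it is the value of an element of $\Lambda$.

Now let $\alpha$ be a Tate class at $s\in U(C)$, with $Z$, $\phi$, $\zeta$ and $\tilde\alpha$ as in Definition \ref{tatedef}. Choose a polydisc $W\subseteq Z_C^{\mathrm{an}}$ around $\zeta$ with $\phi(W)\subseteq U$, and a point $\zeta'\in Z(\Kbar)$ in $W$. By the previous paragraph, $\tilde\alpha(\zeta')=\lambda(\phi(\zeta'))$ for some $\lambda\in\Lambda$. The horizontal sections $\tilde\alpha$ and $\phi^*\lambda$ agree at one point of $W$, hence on all of $W$. In particular $\alpha=\lambda(s)$.
\end{proof}

The next lemma is a residual form of the statement on power series in \cite[\S 5]{mp}. A finiteness argument of the same kind, for tangent spaces of Noether--Lefschetz loci over $\overline{\mathbb F}_p$, appears in \cite[Lemma 4.5]{vlachos}.

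\begin{lemma}\label{avoid}
Let $\Lambda'\subseteq C\langle z_1,\dots,z_d\rangle^r$ be a finite-dimensional $\QQ_p$-vector space. There is a nonzero polynomial $P\in k[z_1,\dots,z_d]$ with the following property. Every nonzero $f\in\Lambda'$, once scaled by an element of $C$ to have Gauss norm $1$, has a component whose reduction divides $P$. In particular, $f(b)\neq0$ for all $b\in\calO_C^d$ with $P(\bar b)\neq0$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda'\neq0$. Choose a $\ZZ_p$-lattice $\Lambda_0\subseteq\Lambda'$. Every nonzero element of $\Lambda'$ has a multiple in the compact set $\Sigma=\Lambda_0\setminus p\Lambda_0$. The Gauss norm is bounded on $\Lambda_0$ and bounded away from zero on $\Sigma$. So there is an $e\geq1$ with $\|p^eg\|<\|f\|$ for all $g\in\Lambda_0$ and $f\in\Sigma$.

For $f\in\Sigma$, scale $f$ to have norm $1$ and let $\bar f\in k[z_1,\dots,z_d]^r$ be its reduction, which is nonzero. By the choice of $e$, the line $k\bar f$ depends only on the class of $f$ in the finite set $\Lambda_0/p^e\Lambda_0$. For each of these finitely many lines choose a nonzero component of a generator, and let $P$ be the product of the chosen components.
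\end{proof}

\begin{proof}[Proof of Proposition \ref{keyprop}]
It suffices to show that every nonempty open subset of $B(C)$ contains a nonempty open subset on which all Tate classes persist. Inside the given set choose a polydisc $W$ such that $\psi(W)$ lies in an affinoid $U$ as in Lemma \ref{finitedim} and such that $\psi^*(\calV/\Fil^0)$ is free on $W$, say of rank $r$. For $\lambda\in\Lambda$, let $f_\lambda\in\calO(W)^r$ be the image of $\psi^*\lambda$ in this quotient. The $f_\lambda$ form a finite-dimensional $\QQ_p$-vector space. Let $P$ be the polynomial that Lemma \ref{avoid} attaches to it, and put
\[W'\coloneqq\{b\in W(C)\mid P(\bar b)\neq0\}.\]
This set is open, and it is nonempty because $k$ is infinite.

Let $b\in W'$ and let $\alpha$ be a Tate class at $\psi(b)$. Then $\alpha=\lambda(\psi(b))$ for some $\lambda\in\Lambda$. Since $\alpha\in\Fil^0$, we have $f_\lambda(b)=0$, and the choice of $P$ forces $f_\lambda=0$. Thus the horizontal section $\psi^*\lambda$ lies in $\Fil^0$ on all of $W$, and $\alpha$ persists.
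\end{proof}

\section{Nowhere density of the special loci}\label{proof-section}

\subsection{Smooth projective families}

Theorem \ref{mainthm} will follow from a statement about monodromy.

\begin{proposition}\label{monodromyprop}
Let $B$ be a smooth irreducible variety over $C$, and let $f\colon\calX\to B$ be smooth and projective with connected fibers. There is a dense open subset $\Omega\subseteq B(C)$ with the following property. Let $b\in\Omega$, let $E\subseteq C$ be an algebraically closed field of definition for $f$ and $b$, and let $E\hookrightarrow\CC$ be an embedding. Then the resulting complex family satisfies $M_b\subseteq G(\calX_b)$.
\end{proposition}

\begin{proof}
Spread out $B$ and $f$ over a smooth finitely generated $K$-subalgebra of $C$. This gives a smooth variety $S$ over $K$ and a smooth projective family over $S$ that pulls back to $f$ along a morphism $\psi\colon B\to S_C$. Let $n$ be its relative dimension and $f^{(i)}$ its $i$-th fiber power. Let $m$ be the integer of Proposition \ref{criterion} for the total cohomology of a fiber. We take for $\Omega$ the set given by Proposition \ref{keyprop} for
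\[\VV=\bigoplus_{j=1}^m R^{2jn}f^{(2j)}_*\QQ_p(jn).\]

Let $b\in\Omega$ and $V=H^*(\calX_b(\CC),\QQ)$. By Theorem \ref{andrethm}, a $G(\calX_b)$-invariant in $T^j(V)$ is a motivated class in $H^{2jn}(\calX_b^{2j})(jn)$, and its de Rham realization $\alpha$ is defined over $E$. Over $C$, the class $\alpha$ is a Tate class by Lemma \ref{motivatedtate}. For $j\leq m$ it therefore persists over $C$, hence over $E$, and hence over $\CC$. Now Proposition \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may replace $B$ by a smooth dense open subvariety, over which an abelian scheme is projective. By Theorem \ref{andrethm}(4), it then suffices to prove the second assertion.

Let $\Omega$ be as in Proposition \ref{monodromyprop} and $b\in\Omega$. Choose $E$ countable, and let $b'$ be a complex point lying over the generic point of the model of $B$ over $E$. Then $\dim G(\calX_{b'})=\dim G(\calX_{\bar\eta})$. Identify the cohomology of $\calX_b$ and $\calX_{b'}$ along a path. Since $M_b\subseteq G(\calX_b)$, every motivated tensor at $b$ extends to a global section over a connected finite \'etale cover of the base. By Theorem \ref{andrethm}(3) it is motivated at $b'$. Hence $G(\calX_{b'})\subseteq G(\calX_b)$, and the dimension does not drop at $b$.
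\end{proof}

Write $\rho_r(X)$ for the dimension of the $\QQ$-span of the classes of algebraic cycles of codimension $r$ on $X$. In \cite{mp}, the jumping locus of $\rho_r$ is shown to be nowhere dense under the $p$-adic variational Hodge conjecture. We can replace this by a hypothesis on the generic fiber.

\begin{cor}
In the situation of Theorem \ref{mainthm}(2), assume that the motivated classes of degree $2r$ on $\calX_{\bar\eta}$ are algebraic. Then the set of $b\in B(C)$ with $\rho_r(\calX_b)>\rho_r(\calX_{\bar\eta})$ is nowhere dense.
\end{cor}

\begin{proof}
For $b\in\Omega$, the proof above shows that parallel transport embeds the algebraic classes on $\calX_b$ into the motivated classes on $\calX_{b'}$, which are algebraic.
\end{proof}

The hypothesis follows from the Hodge conjecture for $\calX_{\bar\eta}$, so it holds, for instance, for the universal family of smooth hypersurfaces of any degree and dimension. We also obtain a statement on Hodge loci that needs no conjecture.

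\begin{cor}\label{hodgecor}
Fix a field isomorphism $\CC\cong\CC_p$. Let $\calX\to B$ be a smooth projective family with connected fibers over a smooth connected complex variety, and assume that its connected monodromy group is almost simple over $\QQ$. Then the union of the irreducible subvarieties of the Hodge locus on which the period map is nonconstant is nowhere dense in $B(\CC_p)$.
\end{cor}

\begin{proof}
Let $Y\subseteq B$ be an irreducible subvariety with nonconstant period map that contains a point $b\in\Omega$. Replace $Y$ by a smooth connected quasi-projective variety surjecting onto it whose algebraic monodromy group $M_Y\subseteq M_b$ is connected. By the theorem of the fixed part, $M_Y\neq1$.

By the global invariant cycle theorem \cite[4.1.1]{deligne}, the $M_Y$-invariants in any tensor space at $b$ form the image of the cohomology of a smooth projective variety under a restriction map. This subspace is a submotive, so it is stable under $G(\calX_b)$. As the semisimple group $M_Y$ is the stabilizer of its invariant tensors, it is normalized by $G(\calX_b)$, and hence by $M_b$. Therefore $M_Y=M_b$. At a very general point of $Y$, the Mumford--Tate group thus contains the connected monodromy group of $B$. By the theorem of the fixed part, such a point is Hodge generic in $B$. So $Y$ does not lie in the Hodge locus.
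\end{proof}

\subsection{Shimura varieties}

Fix $\CC\cong\Qbar_p$. Let $(G,X)$ be a Shimura datum such that the center of $G(\RR)$ is compact. A representation of $G$ over $\QQ$ defines a variation of Hodge structure on each complex Shimura variety $\Sh(G,X)$ of neat level, and a $\QQ_p$-local system on its canonical model. The following result takes the place of Theorem \ref{comparison}.

\begin{theorem}\cite[Theorem 1.2]{lz}, \cite[Theorem 5.3.1]{dllz}\label{dllzthm}
This local system is de Rham, and its associated filtered bundle with connection is canonically isomorphic to the one underlying the variation of Hodge structure. The isomorphisms are functorial in the representation and compatible with tensor products, Hecke operators and morphisms of Shimura data.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{shimurathm}]
Changing the level and passing to the adjoint group are finite morphisms that respect special subvarieties. They are generically \'etale on $B$ and on its preimages, so they preserve the assertion. We may thus assume that $G$ is adjoint, that the level is neat, and that $B$ is smooth and locally closed. Let $V=\Lie G$, and let $m$ be as in Proposition \ref{criterion}. Apply Proposition \ref{keyprop} to the local system attached to $\bigoplus_{j\leq m}T^j(V)$, over a finite extension of $\QQ_p$ containing the reflex field. This gives a dense open subset $\Omega\subseteq B(\CC_p)$.

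The $\Qbar_p$-points of a variety over $\Qbar_p$ are dense in its $\CC_p$-points. So it suffices to show that no $b\in\Omega\cap B(\Qbar_p)$ lies in the Hodge locus. Write $b=[h,g]$, and let $H\subseteq G$ be the Mumford--Tate group of $h$. The center of $H(\RR)$ is compact, because it is fixed by a Cartan involution of $G_\RR$. The point $b$ lies in the image of $\Sh(H,H(\RR)h)$ under the natural map followed by the Hecke operator $g$.

An $H$-invariant $\alpha\in T^j(V)$ is a morphism of $H$-representations $\QQ\to T^j(V)$. It defines a global section of the $\QQ_p$-local system on the canonical model of $\Sh(H,H(\RR)h)$, and Theorem \ref{dllzthm} matches this section with the horizontal section defined by $\alpha$. So $\alpha$ is an \'etale class at $b$, and it persists if $j\leq m$. Proposition \ref{criterion} gives $M_b\subseteq H$.

By the theorem of the fixed part, all Hodge tensors at $b$ now remain Hodge on the universal cover of $B$. The period map of this cover through $h$ therefore takes values in $H(\RR)^+h$. The image of $H(\RR)^+h\times\{g\}$ is the smallest special subvariety containing $b$. Hence every special subvariety through $b$ contains $B$.
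\end{proof}

\subsection{Galois images}

Galois invariant tensors are not known to be rational, so Proposition \ref{criterion} does not apply to them. Persistence will only detect those complex factors of the monodromy group on which the Hodge structure is nontrivial. We reach the other factors by means of Frobenius elements.

Let $A$ be an abelian variety over a number field in $\CC$, and put $V=H^1(A(\CC),\QQ)$ and $G=\MT(A)\subseteq\GL(V)$. After a finite extension of the field, the Zariski closure $H$ of the Galois image in $\GL(V\otimes\QQ_p)$ is connected and contained in $G_{\QQ_p}$.

\begin{theorem}\label{galoisfacts}
In this situation the following hold.
\begin{enumerate}
\item \cite{faltings} The group $H$ is reductive, and it has the same commutant in $\End(V\otimes\QQ_p)$ as $G_{\QQ_p}$.
\item \cite{serre} For infinitely many places, a Frobenius element generates a Zariski dense subgroup of a maximal torus of $H$.
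\item \cite[Theorem 1.1]{kz} At a place of good reduction not dividing $2p$, the geometric conjugacy class of a Frobenius element in $G$ is defined over $\QQ$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{galoisthm}]
Identify $\CC_p$ with $\CC$, and let $f$ denote the structure map of $\calA$. Let $m$ be the integer of Lemma \ref{grouplemma} for the rank of $R^1f_*\QQ_p$. Let $\Omega$ be the intersection of the set from Proposition \ref{monodromyprop} with the set that Proposition \ref{keyprop} gives for $\bigoplus_{j\leq m}T^j(R^1f_*\QQ_p)$.

Fix $b\in\Omega\cap B(\Qbar)$ and let $V$, $G$ and $H$ be attached to $\calA_b$ as above. Put $M=M_b$. We have $M\subseteq G$, so $b$ is Hodge generic and $M$ is normal in $G$. Let $M'\subseteq M_\CC$ be the connected normal subgroup whose Lie algebra is the ideal generated by $\Fil^1\Lie M_\CC$. Like every product of simple factors of $M_\CC$, it is normal in $G_\CC$. We first prove that $M'\subseteq H_\CC$.

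Put $T=\bigoplus_{j\leq m}T^j(V_\CC)$. Choose finitely many Hodge tensors defining $G$, and a $\QQ_p$-basis of the $H$-invariants in $T^j(V\otimes\QQ_p)$ for $j\leq m$. All these tensors define \'etale classes. Consider the $\Qbar_p$-scheme of isomorphisms $V\otimes\Qbar_p\to H^1_{\mathrm{dR}}(\calA_b/\Qbar_p)$ taking each tensor to its \'etale class. It has a point over $\BdR$, hence one over $\CC$. Composing such a point with the Betti--de Rham isomorphism gives an element $g\in\GL(V_\CC)$. Hodge tensors are motivated, so their \'etale classes are their de Rham realizations by the proof of Lemma \ref{motivatedtate}. Thus $g\in G(\CC)$. Put $H'=gH_\CC g^{-1}$. The space $T^{H'}$ is spanned by \'etale classes, so all its elements persist.

The trace form on $T$ is nondegenerate and $G$-invariant, and $\Fil^1T$ is orthogonal to $\Fil^0T$. Let $T'$ be the orthogonal complement of $T^{M'}$. Then $T=T^{M'}\oplus T'$ is a $G_\CC$-stable decomposition. Let $Q\subseteq T'$ be the subspace of persistent vectors and $Q_0$ the radical of the form on $Q$. Both are $M_\CC$-stable by Lemma \ref{persistlemma}. Since $Q\subseteq\Fil^0T$, we have
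\[(\Fil^1\Lie M_\CC)\cdot Q\subseteq Q\cap\Fil^1T\subseteq Q_0.\]
Hence $M'$ acts trivially on $Q/Q_0$. But $T'$ has no trivial $M'$-subquotient, so $Q$ is totally isotropic. On the other hand $(T')^{H'}\subseteq Q$, and the form is nondegenerate on $(T')^{H'}$ because $H'$ is reductive. So $(T')^{H'}=0$, which means that $M'$ fixes $T^{H'}$. Lemma \ref{grouplemma} gives $M'\subseteq H'$, and by normality $M'\subseteq H_\CC$.

Next, the groups $\sigma(M')$ for $\sigma\in\Aut(\CC)$ generate $M_\CC$. Otherwise some $\QQ$-simple ideal of $\Lie M$ would have $\Fil^1=0$. This ideal is a Hodge substructure of $\End(V)$, so it would be of type $(0,0)$. A finite index subgroup of the monodromy group would then preserve a lattice and a definite form on it, and so act through a finite group. This contradicts Zariski density in $M$.

Choose a Frobenius element $\gamma$ satisfying both (2) and (3) of Theorem \ref{galoisfacts}. The Zariski closure $T_\gamma$ of the group it generates is a maximal torus of $H_\CC$, so it contains a maximal torus of $M'$. Then $T_{\sigma(\gamma)}$ contains a maximal torus of $\sigma(M')$. As $\sigma(\gamma)$ is $G(\CC)$-conjugate to $\gamma$ and $\sigma(M')$ is normal, $T_\gamma$ contains a maximal torus of $\sigma(M')$ as well. Hence $T_\gamma$ contains a maximal torus of $M_\CC$, and $H_\CC$ has the same rank as the connected reductive group $H_\CC M_\CC$. By the theorem of Borel and de Siebenthal \cite{bds}, a connected reductive subgroup of maximal rank is the identity component of the centralizer of its center. The center of $H_\CC$ commutes with $G_\CC$ by Theorem \ref{galoisfacts}(1). We conclude that $M_\CC\subseteq H_\CC$.

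Finally, let $\Pi$, $\overline\Pi$ and $\Pi_b$ be the images of $\pi_1(B,b)$, of the geometric fundamental group and of $\Gal(\Qbar/F(b))$. Then $\Lie\Pi=\Lie\overline\Pi+\Lie\Pi_b$. A Lie algebra of matrices has the same derived algebra as its algebraic hull, so
\[\Lie\overline\Pi\subseteq\Lie M_{\QQ_p}\subseteq[\Lie H,\Lie H]\subseteq\Lie\Pi_b.\]
Thus $\Lie\Pi_b=\Lie\Pi$, and $\Pi_b$ is open in $\Pi$.
\end{proof}

\section{A note on fields of definition}\label{note-section}

When the base is a curve, Lemma \ref{avoid} also bounds the number of zeros of each equation. Locally, every point of large degree is therefore generic.

\begin{proposition}\label{degreeprop}
Let $B$ be a smooth geometrically connected curve over $K$, and let $\calX\to B$ be smooth and projective with geometrically connected fibers. Every point of $B(C)$ has a neighborhood $W$ such that the points $b\in W$ with $\dim G(\calX_b)<\dim G(\calX_{\bar\eta})$ are algebraic of bounded degree over $K$. If $K$ is finite over $\QQ_p$, they are all defined over a single finite extension of $K$.
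\end{proposition}

\begin{proof}
In the proof of Proposition \ref{monodromyprop} we can take $S=B$. In the proof of Proposition \ref{keyprop} we can then take a disc $W$ around the given point such that $W$, the trivialization of $\calV/\Fil^0$ and the sections in $\Lambda$ are defined over a finite extension $L$ of $K$. So all $f_\lambda$ lie in $L\langle z\rangle^r$.

If the dimension drops at $b\in W(C)$, then some Tate class at $b$ does not persist, so $b$ is a zero of a nonzero $f_\lambda$. By Lemma \ref{avoid}, one component of $f_\lambda$ has, after scaling, a reduction dividing $P$. By Weierstrass preparation, this component is a unit times a polynomial over $L$ of degree at most $\deg P$. Hence $[L(b):L]\leq\deg P$. The last assertion follows because a finite extension of $\QQ_p$ has only finitely many extensions of bounded degree.
\end{proof}

\begin{remark}
The bound is necessarily local. The quasi-canonical lifts of an ordinary elliptic curve over a finite field are CM points of unbounded degree in a single open residue disc of the $j$-line. They approach the boundary of that disc, in agreement with Proposition \ref{degreeprop}.
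\end{remark}

\end{document}
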